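\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\HH}{\operatorname{HH}}
\newcommand{\THH}{\operatorname{THH}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\op}{\mathrm{op}}

\title{Existence theorem for categorical primitive forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The negative cyclic homology of a $\Z/2$ graded dg category carries a connection in the $\hbar$ direction. To turn the versal deformation of a Calabi-Yau category into a Frobenius manifold with an Euler field, one needs a splitting of the $\hbar$ filtration that is homogeneous for this connection. For isolated hypersurface singularities such a splitting exists by a theorem of M.~Saito, which rests on mixed Hodge theory. We prove that one exists for every smooth and proper $\Z/2$ graded dg category in characteristic zero. The splittings can be chosen for all categories at once, compatibly with functors, tensor products and the higher residue pairing. It follows that every connected smooth and proper Calabi-Yau category has a primitive form, for a suitable choice of volume form. In place of the mixed Hodge structure we use a $p$-adic Frobenius on the nearby cycles at $\hbar=0$, which we construct from topological Hochschild homology.
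\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a field of characteristic zero and let $H$ be a free $K[[\hbar]]$-module of finite rank, with a connection that has a pole of order at most two. We record the connection by the operator $D=\hbar\nabla_{\partial_\hbar}\colon H\to\hbar^{-1}H$. A \emph{splitting} is a $K$-linear section $\beta$ of the projection $H\to H/\hbar H$. It is \emph{homogeneous} if there are endomorphisms $\theta$ and $\mu$ of $H/\hbar H$ with
\begin{equation}\label{birkhoff}
D\beta(x)=\hbar^{-1}\beta(\theta x)+\beta(\mu x).
\end{equation}
When $H$ is the homology of $Q+\hbar\Delta$ in a differential BV algebra, a splitting is the datum from which Terilla \cite{Te} builds a versal solution to the quantum master equation, extending a construction of Barannikov and Kontsevich \cite{BK}. Homogeneity is what gives the resulting Frobenius manifold an Euler field, and it is the central condition in K.~Saito's theory of primitive forms \cite{KSa}. In a $\Z$ graded situation every graded splitting is homogeneous. With only a $\Z/2$ grading, as in Landau-Ginzburg models, Equation \eqref{birkhoff} is an instance of Birkhoff's problem. We solve it for all smooth and proper categories in Theorem \ref{main}, and obtain primitive forms in Corollary \ref{primitive}. We begin with the linear algebra.

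\begin{definition}
We call $H$ quasi-unipotent if $H[\hbar^{-1}]$ has a $K((\hbar))$-basis in which $D=\hbar\partial_\hbar+T$, where $T$ is a constant matrix with rational eigenvalues.
\end{definition}

This condition does not suffice for \eqref{birkhoff}. A classical counterexample is
\begin{equation}\label{counter}
De_1=e_1+\hbar e_2,\qquad De_2=0.
\end{equation}
Here a homogeneous splitting would have $\theta=0$ and $\mu$ with eigenvalues $0$ and $1$. The monodromy would then be trivial, but it is a Jordan block of size two.

Suppose $H$ is quasi-unipotent. Let $V_\alpha\subset H[\hbar^{-1}]$ be the generalized $\alpha$-eigenspace of $D$, and let $N$ be the nilpotent operator $D-\alpha$ on $V_\alpha$. Then $V=\bigoplus_\alpha V_\alpha$ is a $\Q$-graded free $K[\hbar^{\pm1}]$-module with $\deg\hbar=1$. The quotient $V/(\hbar-1)V$ is the space of \emph{nearby cycles}. On it, $N$ is a constant multiple of the logarithm of the unipotent part of the monodromy.

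Every $x\in H[\hbar^{-1}]$ is uniquely an $\hbar$-adically convergent sum $\sum x_\alpha$ with $x_\alpha\in V_\alpha$. The least $\alpha$ with $x_\alpha\neq0$ is the \emph{order} of $x$, and that $x_\alpha$ is its \emph{initial term}. Let $G\subset V$ be the span of the initial terms of elements of $H$. It is a graded free $K[\hbar]$-module with $G[\hbar^{-1}]=V$. Since $\hbar(D-\alpha)$ preserves $H$, the operator
\[\nu:=\hbar N\]
preserves $G$. It has degree one.

\begin{definition}
An Euler operator for $H$ is a $K[\hbar]$-linear endomorphism $\mu$ of $G$ of degree zero that acts by $\alpha$ on the degree $\alpha$ part of $G/\hbar G$ and satisfies $[\mu,\nu]=\nu$.
\end{definition}

The following is a form of M.~Saito's criterion \cite{MSa}.

\begin{theorem}\label{criterion}
Let $\mu$ be an Euler operator and let $U=\bigoplus_\alpha\ker(\mu-\alpha\,|\,G_\alpha)$. Then $H\cap U[\hbar^{-1}]$ is the image of a homogeneous splitting. For this splitting, the operator $\mu$ in \eqref{birkhoff} is diagonalizable with rational eigenvalues, and $\theta$ raises the eigenvalues by at least one. The component $\theta_1$ that raises them by exactly one is conjugate to the operator $N$ on nearby cycles.
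\end{theorem}

The proof uses a lemma that we will need again.

\begin{lemma}\label{lift}
Let $U$ be any graded complement to $\hbar G$ in $G$, and put $U^-=\hbar^{-1}U[\hbar^{-1}]$. Then $H[\hbar^{-1}]=H\oplus U^-$. The component $\tilde x\in H$ of a nonzero $x\in U_\alpha$ has initial term $x$. The map $x\mapsto\tilde x$ takes a basis of $U$ to a $K[[\hbar]]$-basis of $H$ that is also a $K[\hbar^{\pm1}]$-basis of $V$.
\end{lemma}

\begin{proof}
We have $V=G\oplus U^-$. Taking initial terms shows that $H\cap U^-=0$. The order of any element can be raised by subtracting an element of $H+U^-$, and $H$ contains all elements of large order. This gives the decomposition.

Write $\tilde x=x+y$ with $y\in U^-$. If $y$ had order at most $\alpha$, its initial term would lie in $G\cap U^-=0$. So $\tilde x$ has initial term $x$, and therefore a basis of $U$ lifts to a basis of $H$. Moreover $y$ lies in $\bigoplus_{\alpha'>\alpha}U_{\alpha'}[\hbar^{-1}]$, so $x\mapsto\tilde x$ extends to a unipotent automorphism of $V=U[\hbar^{\pm1}]$.
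\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
The space $G_\alpha$ is filtered by the subspaces $\hbar^jG_{\alpha-j}$, and $\mu$ acts on the successive quotients by the distinct scalars $\alpha-j$. Hence $U$ is a graded complement to $\hbar G$. Identify $U$ with $H/\hbar H$ by Lemma \ref{lift} and put $\beta(x)=\tilde x$. The image of $\beta$ is $H\cap U[\hbar^{-1}]$.

The relation $[\mu,\nu]=\nu$ gives $\nu U_\alpha\subset U_{\alpha+1}$, so $D$ preserves $U^-$. For $x\in U_\alpha$ the element $\hbar(D-\alpha)\tilde x$ therefore lies in $H\cap U[\hbar^{-1}]$, and we call it $\beta(\theta x)$. It equals $\nu x$ plus terms of order greater than $\alpha+1$. So $\theta x-\nu x\in\bigoplus_{\alpha'>\alpha+1}U_{\alpha'}$. Finally, the isomorphism $U\to V/(\hbar-1)V$ takes $\nu$ to $N$.
\end{proof}

For a hypersurface singularity, the Euler operator comes from the mixed Hodge structure on vanishing cohomology. No such structure is known for a general category, and the work of this paper is to find a replacement.

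\section{$\Z/2$ graded dg algebras and the main theorem}

\begin{definition}
Let $R=K[t^{\pm1}]$, with $t$ of homological degree $2$. A $\Z/2$ graded dg algebra is a dg algebra $A$ over $R$. It is proper if it is perfect as an $R$-module, and smooth if it is perfect as an $A\otimes_RA^{\op}$-module.
\end{definition}

Every smooth and proper $\Z/2$ graded dg category is Morita equivalent to such an algebra. The circle $\T$ acts on the Hochschild complex $\HH(A/R)$. The negative cyclic homology $\pi_*\HH(A/R)^{h\T}$ is a module over $K[t^{\pm1}][[u]]$, where $u$ has degree $-2$. Put $\hbar=tu$ and
\[\HH(A)=\bigoplus_{i=0,1}\pi_i\HH(A/R),\qquad H(A)=\bigoplus_{i=0,1}\pi_i\HH(A/R)^{h\T}.\]
The $\hbar$ connection of Katzarkov, Kontsevich and Pantev \cite[2.2.5]{KKP} is $D=\nabla_{t\partial_t}-i/2$ on $\pi_i$, where $\nabla$ is Getzler's Gauss-Manin connection \cite{Ge}.

By an \emph{operation} we mean a map
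\[H(A)\to H(A')\qquad\text{or}\qquad H(A_1)\otimes_{K[[\hbar]]}H(A_2)\to H(A')\]
induced by a dg functor $\Perf(A)\to\Perf(A')$, or by the K\"unneth map and a dg functor $\Perf(A_1\otimes_RA_2)\to\Perf(A')$. The product of two odd classes is divided by $t$ to bring it to degree zero. Operations commute with $D$.

\begin{theorem}\label{main}
For every smooth and proper $\Z/2$ graded dg algebra $A$ over $K$, the module $H(A)$ is free with $H(A)/\hbar H(A)=\HH(A)$, and it has a homogeneous splitting. One can choose even splittings $\beta_A\colon\HH(A)\to H(A)$ for all $A$ at once so that:
\begin{enumerate}
\item $D\beta(x)=\hbar^{-1}\beta(\theta x)+\beta(\mu x)$, where $\mu$ is diagonalizable with rational eigenvalues and $\theta$ raises the eigenvalues by at least one;
\item the splittings commute with all operations;
\item the higher residue pairing $\langle\beta x,\beta y\rangle$ is independent of $\hbar$, and so equals the Mukai pairing of $x$ and $y$;
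\item the component $\theta_1$ has the same Jordan form as $N$.
\end{enumerate}
\end{theorem}

For $\Z$ graded algebras, a homogeneous splitting exists by Kaledin's degeneration theorem \cite{Ka2}. In the $\Z/2$ graded setting, such splittings were known for isolated singularities \cite{MSa,Tu1} and tame functions \cite{DS} by Hodge theory, for orbifolds of invertible polynomials \cite{Tu2}, and when Hochschild cohomology is semisimple \cite{AT}. The closest general result is that of Chen \cite{Ch2}, who proved that the connection on periodic cyclic homology is quasi-unipotent and bounded the Jordan blocks of $N$. Freeness of $H(A)$, which is the degeneration of the spectral sequence, and quasi-unipotence are preliminary steps here (Lemmas \ref{frob} and \ref{regular}). Example \eqref{counter} shows that they do not imply the theorem.

We follow Kaledin, Konovalov and Magidson \cite{KKM} and Mathew \cite{Ma} in lifting $A$ to a ring spectrum and using the cyclotomic Frobenius. In the $\Z$ graded case the Frobenius is known to give Fontaine-Laffaille modules \cite{Ka1,PVV}. In our case it covers a substitution $\hbar\mapsto cp\hbar^p$, as in Dwork's theory of exponential sums, and two new difficulties arise. The source of the Frobenius is at first only formally a pullback of $H(A)$, and its matrix could have an essential singularity at $\hbar=0$. Lemmas \ref{converge} and \ref{nearby} remove these difficulties. The last step is modelled on the strictness of maps of Fontaine-Laffaille modules \cite{FL} and on Wintenberger's functorial splitting \cite{Wi}.

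\subsection{A model over the sphere}

Fix finitely many smooth and proper algebras and finitely many operations among them. The letter $A$ stands for any one of the algebras. Until Section \ref{proofsection} we drop the shift by $1/2$ in $D$, which changes none of $G$, $N$ and $\nu$ except for the numbering of degrees.

Smooth and proper algebras, and perfect modules over them, descend along filtered colimits of $E_\infty$-rings. This is To\"en's theorem \cite{To}; see \cite{KKM,Ma} for ring spectra. We recall the argument, since it uses no connectivity. A smooth and proper algebra $A$ is compact as an algebra, so it comes from a compact, hence smooth, algebra $\bA$ at a finite stage. The action of $A$ on itself descends to an $\bA$-module $P$ that is perfect over the base, hence over $\bA$. The compact modules $\bA$ and $P$ are equivalent in the colimit, hence at a finite stage, and there $\bA$ is proper. Functors are given by perfect bimodules, so they descend as well.

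In particular we may assume that $K$ is finitely generated over $\Q$. Choose a transcendence basis $x_1,\dots,x_d$ and a subring $O\subset K$ that is \'etale over $\Z[x_1,\dots,x_d]$, contains $1/2$, and has fraction field $K$. To \emph{localize} $O$ means to invert finitely many nonzero elements. The free $E_\infty$-ring on $x_1,\dots,x_d$ has a unique \'etale extension $\mathbb{S}_O$ with $\pi_0=O$ \cite[7.5]{Lu}. Let
\[\bB=\mathbb{S}_O\{t\}[t^{-1}]\]
be the free $E_\infty$-algebra over it on an invertible class of degree $2$. The colimit of $\bB$ over all localizations of $O$ is $R$. So, after localizing, $A=\bA\otimes_\bB R$ with $\bA$ smooth and proper over $\bB$, and the operations are defined over $\bB$. Localizing again, we may assume that the perfect $\bB$-module $\THH(\bA/\bB)$ is free.

Call a ring spectrum \emph{even} if its odd homotopy groups vanish. The construction of $\bB$ gives the following property.
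\begin{itemize}
\item[$(*)$] If $E$ is an even $E_\infty$-ring, homotopy classes of $E_\infty$-maps $\bB\to E$ correspond to pairs consisting of a ring map $O\to\pi_0E$ and a unit in $\pi_2E$. Each component of the space of maps is simply connected.
\end{itemize}

\begin{definition}
A test ring is an even $E_\infty$-$\Z$-algebra $E$ with a $\T$-action, together with a map $\bB\to E$ of underlying $E_\infty$-rings.
\end{definition}

By $(*)$, an equivariant $\Z$-algebra map between test rings that respects the images of $O$ and $t$ in homotopy groups is a morphism of test rings, in a way that is unique up to homotopy. The map $\bB\to E$ extends uniquely to an equivariant map $\THH(\bB)\to E$ \cite[IV.2]{NS}. Put
\[M(E)=\THH(\bA)\otimes_{\THH(\bB)}E,\qquad \cH_*(E)=\pi_*M(E)^{h\T},\qquad\cH=\cH_0\oplus\cH_1.\]
The module $M(E)$ commutes with base change in $E$ and is symmetric monoidal in $\Perf(\bA)$. If the action on $E$ is trivial, then $M(E)=\THH(\bA/\bB)\otimes_\bB E$. In particular $\cH(R)=H(A)$.

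\subsection{The connection}

Let $E[\epsilon]=E\oplus E$ and $E[\delta]=E\oplus\Sigma^2E$ be the trivial square zero extensions of a test ring $E$. The generator $u\in H^2(B\T;\Z)$ is an equivariant map $E\to\Sigma^2E$. It gives an equivariant algebra map $\eta\colon E[\epsilon]\to E[\delta]$, which we write as $\epsilon\mapsto u\delta$.

A \emph{derivation} of $E$ is an equivariant $\Z$-algebra section $a\colon E\to E[\epsilon]$. Put $d_a=\eta\circ a$. Since $u$ is null when the action is forgotten, $d_a$ agrees on homotopy groups with the inclusion $d_0\colon E\to E[\delta]$. So both are morphisms of test rings. Use $d_0$ to write $\cH_*(E[\delta])=\cH_*(E)\oplus\delta\cH_*(E)$, and define $\nabla_a$ by
\[d_a(x)=x+\delta\,\nabla_ax.\]
Then $\nabla_a(fx)=u\,a(f)x+f\nabla_ax$ for $f\in\pi_*E^{h\T}$. The operator $\nabla_a$ is natural for morphisms that commute with derivations, and it is compatible with functors and with the K\"unneth map.

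For $E=R$ and $a=t\partial_t$ we have $\nabla_a=u\nabla_{t\partial_t}$. Indeed, $\HH(R/K)=R\oplus R\,dt$ is the equalizer of $d_0$ and $d_a$ in algebras augmented to $R$. So $\nabla_a$ is the boundary map of
\[\HH(A/R)\otimes_R\Omega^1_R[1]\to\HH(A/K)\to\HH(A/R).\]
This is Kaledin's description of the Gauss-Manin connection, which agrees with Getzler's \cite[\S3]{PVV}, \cite[\S3.1]{Ch1}. We likewise write $\nabla_a=uD$ for $E=P[t^{\pm1}]$, where $P$ is any $O$-algebra.

\subsection{The Frobenius map}

Let $\fm$ be a maximal ideal of $O$, with residue field $\F$ of characteristic $p$. Let $W$ be the ring of Witt vectors of $\F$, with Frobenius $\sigma$. Lift the images of the $x_i$ to algebraically independent elements of $W$. By Hensel's lemma this gives an embedding $O\subset W$ lifting $O\to\F$. Put
\[X=W[t^{\pm1}],\qquad\Lambda=W((\hbar))^\wedge_p=\Big\{\sum_{j\in\Z}a_j\hbar^j: a_j\in W,\ a_j\to0\text{ as }j\to-\infty\Big\}.\]
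We give $X$ the trivial action and the derivation $a=t\partial_t$.

For $E$ one of $X$, $X[\epsilon]$, $X[\delta]$, let $FE=E^{tC_p}$ be the Tate construction. It is an even $\Z$-algebra through $\Z\to\Z^{hC_p}\to\Z^{tC_p}$, with an action of $\T/C_p\cong\T$. We write $v$ in place of $u$ for the generator attached to this second circle. The cyclotomic Frobenius makes $FE$ a test ring:
\[\THH(\bB)\to\THH(\bB)^{tC_p}\to E^{tC_p}.\]
The cyclotomic Frobenius of $\THH(\bA)$ then gives an equivariant $FE$-linear map
\[\Phi\colon M(FE)\to M(E)^{tC_p}.\]
It is natural in $E$, and natural and monoidal in $\Perf(\bA)$ \cite{NS,AMN}.

We have $\pi_*FX=\F((\hbar))[t^{\pm1}]$. The map $\bB\to FX$ is the composite of $\bB\to X$ with the Tate-valued Frobenius $X\to(X^{\otimes p})^{tC_p}\to X^{tC_p}$ \cite[IV.1, IV.2]{NS}. So it sends $x\in O$ to $x^p$. The ring $X$ is graded by the powers of $t$, so by naturality of the Tate diagonal the image of $t$ lies in $\pi_2(Wt^p)^{tC_p}=\F\,t^pu^{p-1}$. This image is a unit. Hence it is the reduction of
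\[\tau:=c\,t^pu^{p-1}\qquad\text{for some }c\in W^\times.\]

\begin{lemma}\label{frob}
The map $\Phi\colon M(FX)\to M(X)^{tC_p}$ is an equivalence. The module $M(O[t^{\pm1}])$ has a basis that lifts to the homotopy fixed points. In particular $H(A)$ is free and $H(A)/\hbar H(A)=\HH(A)$.
\end{lemma}

\begin{proof}
We use duality as in \cite{AMN,Ma}. The category $\Perf(\bA)$ is dualizable over $\bB$, with dual $\Perf(\bA^{\op})$. So $\pi_*M(FX)$ is perfectly paired with the corresponding module for $\bA^{\op}$, over the graded field $\pi_*FX$. The pairing factors through $\Phi\otimes\Phi$, because $\Phi$ is monoidal and is the identity for the unit $\bB$. Hence $\Phi$ is injective on homotopy groups.

The source has dimension $r=\dim\HH(A)$. The target is $M(X)^{t\T}/p=M(\F[t^{\pm1}])^{t\T}$ \cite[Lemma IV.4.12]{NS}. Its dimension is at most $r$, with equality only if the homotopy fixed point spectral sequence of $M(\F[t^{\pm1}])$ degenerates. So $\Phi$ is an equivalence and this spectral sequence degenerates.

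A first nonzero differential for $M(O[t^{\pm1}])$ would be given by a matrix over $O$ that vanishes modulo every $\fm$. The maximal ideals of $O$ intersect in zero, so there is no such differential.
\end{proof}

Let $Y=(FX)^{h\T}$. The canonical map $X^{h\T}\to Y$ inverts $u$ and takes $pu$ to $v$. Since $Y$ is $v$-complete with $Y/v=FX$, it follows that
\[Y=\big(X^{h\T}[u^{-1}]\big)^\wedge_p,\qquad\pi_*Y=\Lambda[t^{\pm1}].\]
Give $Y$ the trivial action of the second circle. Make it a test ring by $\sigma\colon O\to W$ and $t\mapsto\tau$. Then the counit $Y\to FX$ is a morphism of test rings. We have $\pi_0Y^{h\T}=\Lambda[[w]]$ with $w=\tau v$, and the counit induces the $\Lambda$-algebra map
\begin{equation}\label{ev}
\Lambda[[w]]\to\Lambda,\qquad w\mapsto cp\hbar^p.
\end{equation}
Since $O\to W$ is injective, $\bB\to Y[1/p]$ factors through $R$. By Lemma \ref{frob},
\begin{equation}\label{rational}
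\cH(Y[1/p])=H(A)\otimes_{K[[\hbar]]}\Lambda[1/p][[w]],
\end{equation}
where $K$ acts through $\sigma$ and the variable of $K[[\hbar]]$ goes to $w$. Define two operators on \eqref{rational} by
\begin{align*}
\gamma\big(x\otimes f(\hbar,w)\big)&=x\otimes f\big((1+p)\hbar,w\big),\\
D_Y(x\otimes f)&=pDx\otimes f+x\otimes\partial f,\qquad\partial:=\hbar\partial_\hbar+pw\partial_w.
\end{align*}
The second may introduce a simple pole in $w$. The map \eqref{ev} takes $\partial$ to $\hbar\partial_\hbar$.

Let $e$ be a basis of $H(A)$ consisting of even and odd elements, and let $n\geq1$. The functor $(-)^{h\T}/u^n$ is a finite limit, so it commutes with filtered colimits. Hence, after localizing $O$, the classes $e$ modulo $\hbar^n$ come from classes in $(\Z\otimes\THH(\bA/\bB))^{h\T}/u^n$ that reduce to a basis over $\Z\otimes\bB$. We then say that $e$ is \emph{defined to order $n$}. Every localization of $O$ is made before $\fm$ is chosen.

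\begin{lemma}\label{lattices}
Suppose $e$ is defined to order $n$.
\begin{enumerate}
\item[(a)] The module $\cH(X)$ embeds in $H(A)\otimes W[1/p][[\hbar]]$ and has a $W[[\hbar]]$-basis congruent to $e$ modulo $\hbar^n$. The module $\cH(Y)$ embeds in \eqref{rational} and has a $\Lambda[[w]]$-basis congruent to $e$ modulo $w^n$.
\item[(b)] The operators $\gamma$ and $wD_Y$ preserve $\cH(Y)$.
\item[(c)] The map $\Phi$ induces an isomorphism
\[\cH(Y)\otimes_{\Lambda[[w]]}\Lambda\to\cH(X)\otimes_{W[[\hbar]]}\Lambda\]
which, after inverting $p$, takes $D_Y$ to $D$. It commutes with the operations, up to the unit $c\hbar^{p-1}$ in the case of two odd arguments.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The homotopy fixed point spectral sequence of $M(Y)$ starts with torsion free groups. It maps to that of $M(Y[1/p])$, which degenerates. So it degenerates too, and $\cH(Y)$ embeds in \eqref{rational}. The given classes modulo $w^n$ therefore lift to $\cH(Y)$. Their lifts form a basis of $M(Y)$ as an equivariant $Y$-module, and so a basis of $\cH(Y)$. The same argument applies to $X$.

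(b) The derivation $a$ induces derivations $Fa$ of $FX$ and $a_Y$ of $Y$. The latter kills $W$ and $u$, so it acts on $\Lambda$ by $\hbar\partial_\hbar$, and $a_Y(\tau)=p\tau$. Thus it acts on $\Lambda[[w]]$ by $\partial$. By $(*)$, the map $R\to Y[1/p]$ intertwines $pt\partial_t$ with $a_Y$. Naturality and the Leibniz rule give $\nabla_{a_Y}=vD_Y$, so $wD_Y$ preserves $\cH(Y)$.

The ring $X^{h\T}$ is the algebra of cochains on $B\T$ with values in $X$. Combine the self-map of $B\T$ that multiplies $u$ by $(1+p)^p$ with the automorphism $t\mapsto(1+p)^{1-p}t$ of $X$. The result extends to an $E_\infty$-$\Z$-algebra endomorphism of $Y$. It fixes $W$ and $\tau$, and it multiplies $\hbar$ by $1+p$. So it is a morphism of test rings and acts on $\cH(Y)$. By $(*)$ it fixes the map $R\to Y[1/p]$ up to homotopy, so its action on \eqref{rational} is $\gamma$.

(c) Both $M(Y)$ and $M(X)$ are free as equivariant modules. So the two sides are the homotopy groups, in degrees $0$ and $1$, of $M(FX)^{h\T}$ and $(M(X)^{tC_p})^{h\T}$. Lemma \ref{frob} gives the isomorphism. It is natural and monoidal. The unit $\tau/t=c\hbar^{p-1}$ appears because a product of odd classes is divided by $\tau$ on the left and by $t$ on the right.

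The functor $F$ is exact and lax symmetric monoidal, so it respects trivial square zero extensions. It takes the map $X[\epsilon]\to X[\delta]$ given by $\epsilon\mapsto pu\delta$ to the map $FX[\epsilon]\to FX[\delta]$ given by $\epsilon\mapsto v\delta$. Hence $F(d_{pa})=d_{Fa}$ and $F(d_0)=d_0$. Naturality of $\Phi$ for these two morphisms says that
\[\Phi\circ\nabla_{Fa}=puD\circ\Phi=vD\circ\Phi,\]
where $D$ is extended to $\cH(X)\otimes\Lambda$ by the Leibniz rule. The counit $Y\to FX$ commutes with the derivations, so $\nabla_{Fa}$ is induced by $vD_Y$.
\end{proof}

The next lemma is Chen's theorem \cite{Ch2}. We include a proof because it is now short. Like his, it ends with Katz's criterion: a connection on $O((\hbar))^r$ whose $p$-curvature is nilpotent modulo every maximal ideal of $O$ is regular singular over $K((\hbar))$, with rational exponents. See \cite[Theorem 13.0]{Katz}, and \cite{Ch2} for this formal version.

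\begin{lemma}\label{regular}
$H(A)$ is quasi-unipotent.
\end{lemma}

\begin{proof}
Take a basis $e$ of $\cH(O[t^{\pm1}])$ and localize so that it is defined to order $2$. Let $\theta\hbar^{-1}+\theta'+\cdots$ be the matrix of $D$. In the basis of Lemma \ref{lattices}(a), the matrix of $D_Y$ is $p\,\sigma(\theta)w^{-1}+p\,\sigma(\theta')$ plus a matrix over $w\Lambda[[w]]$. Apply \eqref{ev} and Lemma \ref{lattices}(c). We find that $D$ modulo $\fm$ is isomorphic over $\F((\hbar))$ to
\[\hbar\partial_\hbar+B,\qquad B=c^{-1}\hbar^{-p}\sigma(\theta).\]
The $p$-curvature $D^p-D$ is therefore conjugate to $B^p-B$. In the basis $e$ it has a pole of order at most $p$, whereas a nonzero eigenvalue of $\theta$ modulo $\fm$ would give it an eigenvalue with a pole of order $p^2$. So $B$ is nilpotent, and so is the $p$-curvature.
\end{proof}

\subsection{Convergence}

We now choose bases, treating the even and odd parts separately and writing $r$ for the rank. Bases are written as row vectors. By Lemma \ref{lift} there are elements $m_i\in V_{\alpha_i}$ with $0\leq\alpha_i<1$, integers $l_i$, and a basis $e$ of $H(A)$ with the following properties. The initial term of $e_i$ is $\hbar^{l_i}m_i$, these initial terms form a basis of $G$, and
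\[e=mS,\quad S\in\GL_r(K[\hbar^{\pm1}]),\qquad Dm=mT.\]
The matrix $T$ is constant and block diagonal, and each block is a scalar $\alpha_i$ plus a nilpotent matrix. Let $q$ be a common denominator of the $\alpha_i$, and let $b\geq0$ bound the orders of the poles of $S$ and $S^{-1}$. Operations preserve $V$, so their matrices in these bases are Laurent polynomials.

Localize $O$ so that it contains the coefficients of $T$, $S$, $S^{-1}$ and the operations, so that all primes up to $16qr^2$ are invertible, and so that $e$ is defined to order $n=2b+16$. Put
\[H_O=\bigoplus_iO[\hbar]\,e_i,\qquad G_O=\bigoplus_iO[\hbar]\,\hbar^{l_i}m_i.\]
Let $\varphi\colon O[\hbar]\to W[\hbar]$ be the ring map that is $\sigma$ on $O$ and sends $\hbar$ to $cp\hbar^p$.

\begin{lemma}\label{converge}
There is an isomorphism $\Phi\colon H_O\otimes_\varphi\Lambda\to\cH(X)\otimes\Lambda$ with $D\Phi(x\otimes1)=\Phi(pDx\otimes1)$. It commutes with the operations up to the same units as before.
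\end{lemma}

\begin{proof}
Let $f=eg$ be the basis of $\cH(Y)$ from Lemma \ref{lattices}(a). Thus $g=\sum g_jw^j$ is a matrix over $\Lambda[1/p][[w]]$ with $g\equiv1$ modulo $w^n$. We claim that
\begin{equation}\label{bound}
v_p(g_j)\geq-j/2.
\end{equation}
In this proof $S$ and $T$ denote the images of these matrices under $\sigma$ and $\hbar\mapsto w$. Put $h=SgS^{-1}=\sum h_jw^j$, so that $h\equiv1$ modulo $w^{16}$. Then $mh=fS^{-1}$ is a basis of $\cH(Y)[w^{-1}]$. By Lemma \ref{lattices}(b), the matrices
\[h^{-1}(\gamma h-h)\qquad\text{and}\qquad h^{-1}(\partial h+p[T,h])\]
have entries in $\Lambda((w))$. They vanish modulo $w^{16}$, so their entries lie in $w^{16}\Lambda[[w]]$.

Let $\rho_j\geq0$ be least such that $p^{\rho_j}h_i$ is integral for all $i\leq j$. Then $\rho_j=0$ for $j<16$. For $j\geq16$, multiply the two matrices by $h$ and take the coefficient of $w^j$. This shows that
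\[(\gamma-1)h_j\qquad\text{and}\qquad\hbar\partial_\hbar h_j+p(j+\ad T)h_j\]
have valuation at least $-\rho_{j-16}$. The operators $\gamma-1$ and $p\hbar\partial_\hbar$ multiply $\hbar^i$ by $(1+p)^i-1$ and by $pi$, and these numbers have the same valuation. So $\hbar\partial_\hbar h_j$ has valuation at least $-\rho_{j-16}-1$. Consequently $(j+\ad T)h_j$ has valuation at least $-\rho_{j-16}-2$. By Cramer's rule,
\[v_p(h_j)\geq-\rho_{j-16}-2-\kappa_j,\qquad\kappa_j:=v_p\det(j+\ad T).\]
Induction gives $\rho_j\leq j/8+\kappa_1+\cdots+\kappa_j$.

The determinant of $i+\ad T$ is the product of $r^2$ numbers $i+\alpha-\alpha'$, where $\alpha$ and $\alpha'$ are eigenvalues of $T$. For fixed $\alpha,\alpha'$ and $1\leq i\leq j$, the numbers $q(i+\alpha-\alpha')$ are distinct positive integers no larger than $2qj$. Hence
\[\kappa_1+\cdots+\kappa_j\leq r^2\,v_p\big((2qj)!\big)\leq\frac{2qr^2j}{p-1}\leq\frac j8,\]
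and $\rho_j\leq j/4$. Since $g=S^{-1}hS$, we get $v_p(g_j)\geq-(j+2b)/4$. As $g_j=0$ for $0<j<n$, this proves \eqref{bound}.

The series that satisfy \eqref{bound} form a ring $\Omega\supset\Lambda[[w]]$, stable under $\partial$. The geometric series shows that $g\in\GL_r(\Omega)$. So $e$ is a basis of $\cH(Y)\otimes\Omega$. The substitution \eqref{ev} converges on $\Omega$ and gives a ring map $\Omega\to\Lambda$ that takes $\partial$ to $\hbar\partial_\hbar$. Therefore $\cH(Y)\otimes_{\Lambda[[w]]}\Lambda=H_O\otimes_\varphi\Lambda$, compatibly with the connection and the operations. Now apply Lemma \ref{lattices}(c).
\end{proof}

\subsection{The Frobenius on nearby cycles}

Elements of $\Lambda$ may have infinitely many negative powers of $\hbar$, so they have no initial terms. We show that this does not happen for the entries of $\Phi$.

\begin{lemma}\label{nearby}
The map $\Phi$ is an isomorphism over $W((\hbar))$. It induces an isomorphism
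\[\Phi\colon G_O\otimes_\varphi W[\hbar^{\pm1}]\to G_O\otimes_{O[\hbar]}W[\hbar^{\pm1}]\]
that commutes with $\nu$ and with the operations, up to units of $W[\hbar^{\pm1}]$.
\end{lemma}

\begin{proof}
The $p$-adic Banach space $\cH(X)\otimes\Lambda[1/p]$ has two useful bases over $\Lambda[1/p]$. The first is $\bar m=\Phi(m\otimes1)$, in which $D=\hbar\partial_\hbar+p\,\sigma(T)$. The second is $m'=fS^{-1}$, where $f$ is now the basis of $\cH(X)$ from Lemma \ref{lattices}(a). We have $m'=mh'$ with $h'\equiv1$ modulo $\hbar$. So the matrix of $D$ in the basis $m'$ has entries in $W[[\hbar]]$ and constant term $T$. Thus
\[\cL=\bigoplus_iW[[\hbar]][1/p]\,m'_i\]
is a closed subspace that is stable under $D$.

Expand $x\in\cL$ as $\sum x_{ij}\hbar^j\bar m_i$ with $x_{ij}\in W[1/p]$. For $\lambda\in\frac1q\Z$, let $x_\lambda$ be the sum of the finitely many terms with $j+p\alpha_i=\lambda$. It is a generalized $\lambda$-eigenvector of $D$. We claim that $x_\lambda\in\cL$.

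Let $\Pi_k$ be the projection onto the terms with $j+p\alpha_i\equiv\lambda$ modulo $p^k$, and consider the polynomial
\[P(z)=\binom{z-\lambda-1}{p^k-1}.\]
By Lucas's theorem, for $z\in\Z_p$ the value $P(z)$ is $1$ modulo $p$ if $z\equiv\lambda$ modulo $p^k$, and is $0$ modulo $p$ otherwise. So as $l\to\infty$, the powers $P^{p^l}$ converge uniformly on $\Z_p$ to the characteristic function of $\lambda+p^k\Z_p$. Each derivative of $P^{p^l}$ of fixed positive order is $p^l$ times a function bounded independently of $l$, so it tends uniformly to zero. In the expansion above, $D$ is the sum of the diagonal operator $j+p\alpha_i$ and a bounded nilpotent operator that commutes with it. By Taylor's formula, $P(D)^{p^l}\to\Pi_k$ in operator norm. Hence $\Pi_kx\in\cL$.

As $k\to\infty$, the exponents $j$ that occur in $\Pi_kx-x_\lambda$ leave every bounded set. After multiplication by one fixed power of $p$, the coordinates of $\Pi_kx-x_\lambda$ therefore lie in $\Lambda$ and tend to zero $\hbar$-adically modulo each power of $p$. Multiplication by a fixed matrix over $\Lambda[1/p]$ preserves this property. So each Laurent coefficient of the $m'$-coordinates of $\Pi_kx$ converges to the corresponding coefficient for $x_\lambda$. The coefficients of negative powers vanish, which proves the claim.

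A nonzero generalized eigenvector in $\cL$ has eigenvalue $\lambda\geq0$. Indeed, if $\hbar^j$ is the lowest power in its $m'$-coordinates, then $\lambda$ is an eigenvalue of $j+T$. Hence $x_{ij}=0$ for $j\leq-p$. Define $\Theta\in\GL_r(\Lambda)$ by $f=\Phi(e\otimes1)\Theta$. Taking $x=m'_i$, we see that the entries of $\Theta$ have poles of finite order, so they lie in $W((\hbar))$.

The determinant of $\Theta$ is nonzero modulo $p$. By Weierstrass preparation it is a unit of $W((\hbar))$ times a monic polynomial whose roots lie in $0<|\hbar|<1$. The logarithmic derivative $\hbar\partial_\hbar\log\det\Theta$ is the difference of the traces of the two connection matrices. So it lies in $W((\hbar))[1/p]$ and has no pole in that region. The polynomial is therefore $1$, and $\Theta\in\GL_r(W((\hbar)))$.

Extend scalars to $W[1/p]((\hbar))$. There $\Phi$ is an isomorphism of quasi-unipotent connections. So it preserves generalized eigenspaces and commutes with taking initial terms. The source lattice has the basis $e_i\otimes1$, with initial terms $\hbar^{l_i}m_i\otimes1$. The target lattice $\cH(X)[\hbar^{-1}]$ has the basis $m'_i$, with initial terms $m_i$. In both cases these initial terms are linearly independent over $W[\hbar^{\pm1}]$, so their $W[\hbar^{\pm1}]$-span is the span of all initial terms of the lattice. This gives the stated isomorphism, and it commutes with the operations as before. Comparing the nilpotent parts of $D$ gives $N\Phi=\Phi\,(pN\otimes1)$. Since $\varphi(\hbar)=cp\hbar^p$, this reads
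\[\Phi\,(\nu\otimes1)=c\hbar^{p-1}\,\nu\,\Phi.\qedhere\]
\end{proof}

\subsection{Proof of the main theorem}\label{proofsection}

We restore the shift by $1/2$, so that operations have degree zero on $G$. By Lemma \ref{frob}, the module $H(A)$ commutes with extension of the ground field. So freeness and quasi-unipotence hold over any $K$, and $G$ also commutes with field extension.

We look for even Euler operators $\mu_A$ such that every operation $\xi$ satisfies
\begin{equation}\label{commute}
\mu_{A'}\xi=\xi\mu_A\qquad\text{or}\qquad\mu_{A'}\xi=\xi(\mu_{A_1}\otimes1+1\otimes\mu_{A_2}),
\end{equation}
according to its number of arguments. First consider finitely many algebras and operations, so that the preceding subsections apply. On the graded free module
\[\mathcal E=K[\hbar]\oplus\bigoplus_A\End^{\mathrm{even}}_{K[\hbar]}G(A)\]
define a $K[\hbar]$-linear map $L$ as follows. The components of $L(z,(\mu_A))$ are the endomorphisms $[\mu_A,\nu_A]-z\nu_A$ and the differences of the two sides of \eqref{commute}, with one component for each choice of parities of the arguments. After a shift in the grading of the target, $L$ is homogeneous. Let $s$ be its rank over $K(\hbar)$, and let $L_0$ be its reduction modulo $\hbar$. We claim that $L_0$ also has rank $s$.

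The map $L$ is defined over $O[\hbar]$. Localize $O$ so that some minor of size $s$ has an invertible coefficient, and then choose any $\fm$. By Lemma \ref{nearby}, conjugation by $\Phi$, followed by multiplication of each component by a unit, identifies the two maps
\[L\otimes_\varphi W[\hbar^{\pm1}]\qquad\text{and}\qquad L\otimes_{O[\hbar]}W[\hbar^{\pm1}].\]
Reduce modulo $p$. The second map has rank $s$ over $\F(\hbar)$. Since $\varphi(\hbar)$ is divisible by $p$, the first map becomes the Frobenius twist of $L_0$ modulo $\fm$. So $L_0$ has rank at least $s$, and the claim follows.

The kernel of $L$ is a graded direct summand of $\mathcal E$. By the claim, it maps onto $\ker L_0$. Let $\bar\mu_A$ be multiplication by $\alpha$ on the degree $\alpha$ part of $G(A)/\hbar G(A)$. Then $(1,(\bar\mu_A))$ lies in $\ker L_0$, because $\nu$ has degree one and the operations have degree zero. A lift of degree zero to $\ker L$ has $z=1$, so it is a family of Euler operators satisfying \eqref{commute}.

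Now take all algebras, up to quasi-isomorphism, and all operations. The conditions on the $\mu_A$ are affine linear equations over $K$ in their matrix coefficients, and each equation involves finitely many unknowns. Such a system is inconsistent only if a finite linear combination of the equations reads $0=1$. We have shown that every finite subsystem has a solution, so the whole system has one.

Reflection of the circle gives an isomorphism $*\colon H(A)\to H(A^{\op})$ that is semilinear for $\hbar\mapsto-\hbar$. It is involutive, commutes with $D$, and takes each operation to the operation of the opposite functor \cite{Sh2}. So the operators $*^{-1}\mu_{A^{\op}}*$ form another solution. Averaging the two solutions, we may assume that $\mu$ commutes with $*$.

Let $\beta_A$ be the splitting given by Theorem \ref{criterion}. Then (1) and (4) hold. The operations and $*$ preserve $H$ and $U$, so they preserve $H\cap U[\hbar^{-1}]$. This proves (2), and shows that $\beta$ commutes with $*$. Up to a sign depending on parities, the higher residue pairing is $\langle x,y\rangle=\xi(x\otimes *y)$, where
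\[\xi\colon H(A)\otimes H(A^{\op})\to H(R)=K[[\hbar]]\]
is the operation given by the diagonal bimodule \cite{Sh2}. The image of $\beta_R$ is $K$, so (3) follows from (2). This completes the proof of Theorem \ref{main}.\qed

\section{Examples}

\subsection{Calabi-Yau algebras}

Categorical primitive forms were introduced in \cite{CLT}. Amorim and Tu \cite[Theorem 1.1]{AT} proved the following for a smooth and proper Calabi-Yau category whose spectral sequence degenerates. Primitive forms on its versal deformation correspond bijectively to splittings that are homogeneous, make the higher residue pairing constant, and have the volume form $\omega\in\HH(A)$ as an eigenvector of $\mu$. Each primitive form makes the formal moduli space a Frobenius manifold with an Euler field.

Call $A$ \emph{weakly Calabi-Yau} if its linear dual is quasi-isomorphic, as a bimodule, to $A$ or $A[1]$. Call it \emph{connected} if the Hochschild cohomology $\HH^*(A)$ is a local ring with residue field $K$. Idempotents of $\HH^*(A)$ split $\Perf(A)$. So over an algebraically closed field, every smooth and proper algebra is Morita equivalent to a finite product of connected ones.

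\begin{corollary}\label{primitive}
Let $A$ be smooth, proper, connected and weakly Calabi-Yau. Then $A$ has a Calabi-Yau structure that extends to a primitive form. In particular, its formal moduli space is a Frobenius manifold with an Euler field.
\end{corollary}

\begin{proof}
The Mukai pairing is nondegenerate \cite{Sh1}. Together with the bimodule quasi-isomorphism, it makes $\HH(A)$ a free $\HH^*(A)$-module of rank one. An even or odd class $\omega$ is a generator exactly when the trace $\langle\omega,-\rangle$ is nondegenerate on $A$. Since $A$ is connected, the classes that are not generators form a hyperplane. Since $\mu$ is even and diagonalizable, it has an even or odd eigenvector $\omega$ outside this hyperplane.

Pairing with $\beta(\omega)$ extends the trace to cyclic homology. This is a Calabi-Yau structure in the sense of \cite[\S10]{KS}, with volume form $\pm\omega$. By Theorem \ref{main}, the spectral sequence degenerates and $\beta$ satisfies the three conditions of Amorim and Tu.
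\end{proof}

\subsection{Landau-Ginzburg orbifolds}

Let $f\in\mathbb C[[x_1,\dots,x_n]]$ have an isolated singularity, and let $\Gamma\subset\operatorname{SL}_n(\mathbb C)$ be a finite group preserving $f$. The category of $\Gamma$-equivariant matrix factorizations of $f$ is smooth, proper and weakly Calabi-Yau \cite{PV,Tu1}. So each of its connected factors has a primitive form. Tu \cite{Tu2} constructed one when $f$ is an invertible polynomial and $\Gamma$ is diagonal. Here $f$ need not be quasi-homogeneous and $\Gamma$ need not be abelian.

When $\Gamma$ is trivial, $H(A)$ is the formal Brieskorn lattice of $f$ \cite{Tu1}. We recover M.~Saito's good basis \cite{MSa}, now without Hodge theory. Part (4) becomes Varchenko's theorem comparing the monodromy with multiplication by $f$ \cite{Va}. For general $A$, part (4) determines the whole Jordan form of $N$. In particular $\theta^j=0$ implies $N^j=0$, which recovers the bound in \cite{Ch2}.

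\subsection{Spectra, functors and Chern characters}

The eigenvalues of $\mu_A$ are the degrees of $G/\hbar G$, so they do not depend on any choice. We call them the \emph{spectrum} of $A$.

\begin{corollary}
For smooth and proper $\Z/2$ graded dg algebras the following hold.
\begin{enumerate}
\item A $K$-linear combination of dg functors that acts by zero on Hochschild homology acts by zero on negative and periodic cyclic homology.
\item The spectrum is symmetric about $0$, and the Chern character of every perfect module lies in $\ker\mu$. If $0$ is not in the spectrum of $A$, the Euler form on $\Perf(A)$ vanishes.
\end{enumerate}
\end{corollary}

\begin{proof}
The splittings identify $H(A)$ with $\HH(A)[[\hbar]]$ naturally in $A$, which gives (1). We have $\mu_R=0$. Equation \eqref{commute} for the diagonal bimodule then says that $\mu$ is skew for the Mukai pairing, so the spectrum is symmetric. A perfect module is a functor $\Perf(R)\to\Perf(A)$, and its Chern character is the image of $1$. So it is killed by $\mu$. Up to sign, the Euler form is the Mukai pairing of the Chern characters \cite{Sh1}.
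\end{proof}

\section{Concluding remarks}

In the physical language of \cite{Te}, a splitting extends each classical observable to a quantum observable. Theorem \ref{main} says that for smooth and proper categories the extensions can be chosen to carry definite rational charges, although the theory itself has only a $\Z/2$ grading. The charges add under tensor products and are preserved by all functors. A splitting with property (3) is also the extra datum on which Costello's higher genus invariants of a Calabi-Yau category depend \cite{Co}.

The splittings are not unique, and we do not claim that for a Fukaya category ours agrees with the one defined by the open-closed map. The Frobenius manifolds we obtain are formal. The argument also does not produce the rational structure on periodic cyclic homology predicted in \cite{KKP}. It shows that the existence of primitive forms does not depend on that prediction.

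\end{document}
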